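# Solving Semirandom and Smoothed Planted CSPs below $n^{k/2}$ with a Reweighted SDP

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an $n^{O(\ell)}$-time algorithm that satisfies a $1-o(1)$ fraction of the constraints of a planted Boolean $k$-CSP on an *arbitrary* hypergraph, once there are $\tilde\Omega(n(n/\ell)^{k/2-1})$ constraints. Up to logarithmic factors, this is the trade-off known for refutation and for fully random instances. It answers an open question of Basu, Hsieh, Lin and Manohar. The algorithm also solves smoothed planted instances, and noisy $k$-XOR with non-uniform noise and a monotone adversary.

Our analysis resembles the crude-SDP method that McKenzie, Mehta and Trevisan applied to semirandom independent sets. The new ingredient is a reweighting theorem, proved by hypercontractivity, which turns an additive sum-of-squares refutation bound into a relative one.

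## 1. Introduction

Fix $k\ge2$. Constants in $O(\cdot)$ and $\lesssim$ depend only on $k$. "With high probability" means with probability $1-O(n^{-10})$.

An instance has $n$ variables and $m$ *scopes* in $[n]^k$, with repetitions allowed. For $x\in\{\pm1\}^n$, let $x[c]\in\{\pm1\}^k$ be the restriction of $x$ to the $c$-th scope. Constraint $c$ is $P(\lambda_c\odot x[c])=1$. Here $P:\{\pm1\}^k\to\{0,1\}$ is a predicate, $\lambda_c\in\{\pm1\}^k$ is a literal pattern, and $\odot$ is the entrywise product.

In the **semirandom planted model** [GHKM23], the scopes and the planted assignment $x^*$ are arbitrary. The vectors $\lambda_c\odot x^*[c]$ are drawn independently from an unknown distribution $Q$ on $P^{-1}(1)$.

### 1.1 Previous results

**Refutation.** Instances with $\tilde\Omega(n(n/\ell)^{k/2-1})$ constraints can be refuted in time $n^{O(\ell)}$. This holds for random instances [RRS17] and for semirandom and smoothed ones [GKM22, HKM23]. It is essentially optimal for sum-of-squares [KMOW17].

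**Search on random hypergraphs.** Feldman, Perkins and Vempala [FPV15] gave a polynomial-time algorithm at $\tilde O(n^{k/2})$ constraints. Basu, Hsieh, Lin and Manohar [BHLM26] obtained the full trade-off. Sharper bounds are in [Mao26, Kot26, SH26]. Anderson, Manohar and Xu [AMX26] allow arbitrary literals, but need a random or certifiably expanding hypergraph.

**Search on arbitrary hypergraphs.** The best result we know is the polynomial-time algorithm of Guruswami, Hsieh, Kothari and Manohar [GHKM23].

- It satisfies a $1-\varepsilon$ fraction of the constraints when $m\gtrsim \varepsilon^{-9}n^{k/2}\log^3n$.
- For $k$-XOR with noise rate $(1-\gamma)/2$, it discards $\varepsilon m$ equations and identifies the corrupted ones among the rest, when $m\gtrsim\varepsilon^{-5}\gamma^{-4}n^{k/2}\log^3n$.

Extending this approach to running time $n^{O(\ell)}$ loses a factor $\mathrm{poly}(\ell)$, because Kikuchi graphs expand poorly [BHLM26, §2.1]. A semirandom search algorithm with the refutation trade-off is left as an open question in [BHLM26, §1.1].

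### 1.2 New results

For an integer $1\le\ell\le n/2$ and $\gamma\in(0,1]$, put
$$
d=n\Big(\frac n\ell\Big)^{k/2-1}\ln\frac{2n}{\ell},\qquad
D(\gamma)=\frac{d\,L^2\ln(2L/\gamma)}{\gamma^2},\quad\text{where } L=\ln\frac{2mn}{\gamma}.
$$
Thus $D(\gamma)=\tilde O(\gamma^{-2}n(n/\ell)^{k/2-1})$. Each algorithm below is randomized and is given its parameter $\varepsilon$ or $\gamma$. Its running time is $n^{O(\ell)}$ times a polynomial in $m$ and the inverse of that parameter.

**Theorem 1 (semirandom planted CSPs).** There is a constant $C=C(k)$ and an algorithm with the following guarantee. On a semirandom planted instance with $m\ge C\,D(\varepsilon)$, with high probability it outputs an assignment satisfying at least $(1-\varepsilon)m$ constraints.

This answers the question. For example, planted 3-SAT on any hypergraph with $n^{3/2-\alpha}$ clauses, $0<\alpha<1/2$, can be $(1-o(1))$-satisfied in time $\exp(\tilde O(n^{2\alpha}))$. One should not expect to satisfy every constraint, since the instance may contain a disjoint, much sparser instance [GHKM23].

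**Theorem 2 (noisy XOR).** Take any $m$ parity equations, each on at most $k$ variables, that are satisfied by $x^*$. Flip the right-hand side of each equation $c$ independently, with an unknown probability $\eta_c\le(1-\gamma)/2$. Then let an adversary undo any of the flips.

There is an algorithm that discards $O(D(\gamma))$ equations, chosen without looking at the right-hand sides. With high probability it identifies exactly which of the remaining equations are corrupted.

**Theorem 3 (smoothed planted CSPs).** Let each constraint have its own predicate $P_c$. Suppose the vectors $\lambda_c\odot x^*[c]$ are independent, with arbitrary unknown distributions $Q_c$ on $P_c^{-1}(1)$. Suppose each $Q_c$ gives every point of $P_c^{-1}(1)$ probability at least $\gamma$.

There is an algorithm that with high probability satisfies all but $O(D(\gamma))$ constraints.

Theorem 3 covers the planted version of Feige's smoothed model [Fei07]. Start from a worst-case instance satisfied by $x^*$. Flip each literal independently with probability $\eta\le1/2$, and undo the flips in any constraint that $x^*$ now violates. Then $\gamma=\eta^k$ works.

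These results are new even in polynomial time. At $\ell=1$ they improve the factors $\varepsilon^{-9}$ and $\varepsilon^{-5}\gamma^{-4}$ of [GHKM23] to $\tilde O(\varepsilon^{-2})$ and $\tilde O(\varepsilon^{-1}\gamma^{-2})$. For constant $\varepsilon$ and $\gamma$, our bound at $\ell=1$ is larger than theirs by a factor $\log\log n$. The scale $\gamma^{-2}n(n/\ell)^{k/2-1}$ matches the low-degree lower bounds that hold already for random hypergraphs [Mao26, SH26].

All three theorems follow from one statement. For $u\in\{\pm1\}^k$ and $J\subseteq[k]$, write $u_J=\prod_{j\in J}u_j$, and put $\chi_{c,J}(x)=x[c]_J$.

**Theorem 4.** Fix the scopes, the assignment $x^*$, and a family $\mathcal J_c$ of nonempty subsets of $[k]$ for each $c$. Let $f_1,\dots,f_m:\{\pm1\}^k\to[0,1]$ be independent random functions such that:

- **(a)** $f_c(u)$ is a linear combination of $1$ and the $u_J$ with $J\in\mathcal J_c$.
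- **(b)** $\mathbb E f_c(u)\ge\mathbb E f_c(x^*[c])+\gamma$ whenever $u_J\ne\chi_{c,J}(x^*)$ for some $J\in\mathcal J_c$.

An adversary who sees everything chooses functions $f'_c:\{\pm1\}^k\to[0,1]$ such that:

- **(c)** $f'_c(u)-f'_c(x^*[c])\ge f_c(u)-f_c(x^*[c])$ for all $u$.

From the scopes, the families $\mathcal J_c$ and $\gamma$, an algorithm computes a set $A\subseteq[m]$ with $m-|A|=O(D(\gamma))$. Given also the $f'_c$, with high probability it outputs $\chi_{c,J}(x^*)$ correctly for all $c\in A$ and $J\in\mathcal J_c$.

### 1.3 The idea

McKenzie, Mehta and Trevisan [MMT20], following [KMM11, MMV12], use a *crude SDP*. This is a program that does not relax the problem at hand, but is designed so that its optimum collapses onto the planted solution. They prove the collapse by comparing the optimum with a collapsed solution. The random part of the input is controlled uniformly over all feasible points, by Grothendieck's inequality. A monotone adversary cannot harm this comparison.

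We make a similar comparison, with a sum-of-squares bound (Theorem 5) in place of Grothendieck's inequality. Such a bound is additive, so it leaves a few errors. In [MMT20] a greedy step finishes the job. Here, as in [GHKM23], we finish by Gaussian elimination, which tolerates no errors.

We therefore reweight the constraints, giving up on a few of them, so that the uniform bound becomes *relative*. The weights are computed by simulating pure noise, and no expansion is used.

The existence of the weights is the heart of the paper. It uses minimax, hypercontractivity, and the closure of pseudo-expectations under entrywise products. Combining a closure property with minimax to discard a few coordinates is inspired by Brakensiek and Guruswami's work on sparsification [BG25].

## 2. Tools

Put $R=2^k$ and $t=2k\ell$. The letters $\xi,\xi'$ denote vectors of independent uniform signs.

A *pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ on functions of degree at most $2t$ on $\{\pm1\}^n$, such that $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}g^2\ge0$ whenever $\deg g\le t$. We identify it with its moments $\nu_S=\tilde{\mathbb E}\prod_{i\in S}x_i$. The conditions say that $\nu_\emptyset=1$ and that $(\nu_{S\triangle T})_{|S|,|T|\le t}$ is positive semidefinite.

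The set $\mathcal M$ of such $\nu$ is compact and convex. It contains the evaluation at every $x$, and its points satisfy $|\nu_S|\le1$. We use four facts.

**(P1)** If $g\ge0$ depends on at most $k$ variables, then $\tilde{\mathbb E}g\ge0$. Indeed, $g=(\sqrt g)^2$.

**(P2)** $\mathcal M$ is closed under entrywise products, by the Schur product theorem.

**(P3)** Let $u,v$ be vectors of monomials of degree at most $t$, and let $\Gamma_1,\Gamma_2$ be positive diagonal matrices. Then
$$\tilde{\mathbb E}\,u^\top Xv\le\|\Gamma_1^{-1/2}X\Gamma_2^{-1/2}\|\sqrt{\operatorname{tr}\Gamma_1\operatorname{tr}\Gamma_2}.$$
This follows by writing the moment matrix as a Gram matrix of unit vectors.

**(P4)** A point of $\mathcal M$ that optimizes a given linear function up to additive error $\delta$ can be found in time polynomial in $n^{\ell}$, the input length and $\log(1/\delta)$. This is the ellipsoid method. In the coordinates $S\neq\emptyset$, $\mathcal M$ contains a ball of radius $n^{-O(\ell)}$ about the origin, so the output can be made exactly feasible.

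We also use four standard inequalities.

**Contraction** [SB14, Lemma 26.9]. If each $\phi_i$ is $a$-Lipschitz and $U$ is bounded, then
$$\mathbb E\sup_{u\in U}\sum_i\xi_i\phi_i(u_i)\le a\,\mathbb E\sup_{u\in U}\sum_i\xi_iu_i.$$

**Hypercontractivity** [OD14, Chapters 9–10]. Let $T_\rho f(\xi)$ be the expectation of $f$ at a $\rho$-correlated copy of $\xi$. If $1<p\le q$ and $\rho^2\le(p-1)/(q-1)$, then $\|T_\rho f\|_q\le\|f\|_p$.

**Matrix Khintchine** [Tro15, Theorem 4.1.1]. For $N_1\times N_2$ matrices $B_i$,
$$\mathbb E\Big\|\sum_i\xi_iB_i\Big\|\le\Big(2\ln(N_1+N_2)\max\Big\{\Big\|\sum_i B_iB_i^\top\Big\|,\Big\|\sum_i B_i^\top B_i\Big\|\Big\}\Big)^{1/2}.$$

**Decoupling** [FR13, Theorem 8.11]. For a convex function $F$ and vectors $v_{ij}$,
$$\mathbb EF\Big(\sum_{i\ne j}\xi_i\xi_jv_{ij}\Big)\le\mathbb EF\Big(4\sum_{i\ne j}\xi_i\xi'_jv_{ij}\Big).$$

Our substitute for Grothendieck's inequality is the following.

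**Theorem 5.** There is a constant $K=K(k)$ such that, for any monomials $\chi_1,\dots,\chi_M$ of degree at most $k$ (repetitions allowed),
$$\mathbb E_\xi\max_{\tilde{\mathbb E}\in\mathcal M}\sum_{c=1}^M\xi_c\tilde{\mathbb E}\chi_c\le K\sqrt{dM}.$$

This says that $O(d/\varepsilon^2)$ equations suffice to refute semirandom $k$-XOR to advantage $\varepsilon$. For even $k$ it is essentially due to Hsieh, Kothari and Mohanty [HKM23]. For odd $k$ their bound has $\varepsilon^{-4}$ in place of $\varepsilon^{-2}$. Section 6 proves both cases.

## 3. From an additive bound to a relative one

Let $I=\{(c,J):J\in\mathcal J_c\}$, and define the compact convex set
$$\mathcal Y=\big\{(1-\tilde{\mathbb E}\chi_{c,J})_{(c,J)\in I}:\tilde{\mathbb E}\in\mathcal M\big\}\subseteq[0,2]^I .$$
It contains $0$. We first show that Theorem 5 holds at every scale near $0$.

**Lemma 6.** Let $I'\subseteq I$, let $a>0$, and let $0\le b_i\le b$ for $i\in I'$. Then
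$$\mathbb E\max_{y\in\mathcal Y}\sum_{i\in I'}\xi_ib_i\min(y_i,a)\le e\,abK\sqrt{d|I'|}.$$

*Proof.* For $\nu\in\mathcal M$, the entrywise exponential
$$\exp\big(-(1-\nu)/a\big)=\sum_{j\ge0}\frac{e^{-1/a}a^{-j}}{j!}\,\nu^{\odot j}$$
is a convex combination of entrywise powers of $\nu$. By (P2) it lies in $\mathcal M$.

We have $\min(y_i,a)=a\,\phi(e^{-y_i/a})$, where $\phi(u)=-\ln\max(u,1/e)$ is $e$-Lipschitz. Apply contraction and then Theorem 5. ∎

Fix $\beta,\delta\in(0,1]$. For $w\in[0,1]^m$, define
$$
|y|_w=\sum_{(c,J)\in I}w_cy_{c,J},\qquad
\Phi(w)=\mathbb E_\xi\max_{y\in\mathcal Y}\Big[\sum_{(c,J)\in I}w_c\xi_{c,J}y_{c,J}-\beta|y|_w\Big].
$$
A tiny value of $\Phi(w)$ means that the noise is at most about $\beta|y|_w$, simultaneously for all $y$. Set
$$
\Lambda=1+\log_2\frac{3R}\delta,\qquad s=2\ln\frac{2eR\sqrt\Lambda}{\beta},\qquad D_0=\frac{64e^6K^2R\,s\Lambda^2d}{\beta^2},
$$
and let $W=\{w\in[0,1]^m:\sum_c(1-w_c)\le D_0\}$.

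**Proposition 7 (reweighting).** Some $w\in W$ has $\Phi(w)\le\delta m$.

*Proof.* If $D_0\ge m$, take $w=0$. Assume $D_0<m$.

**Step 1: minimax.** $\Phi(w)$ is the maximum, over all maps $y:\{\pm1\}^I\to\mathcal Y$, of
$$\mathbb E\sum_{c,J}w_c(\xi_{c,J}-\beta)\,y_{c,J}(\xi).$$
This expression is bilinear in $w$ and the map $y$, and both range over compact convex sets in finite dimension. By the minimax theorem, it suffices to fix the map $y$ and find $w\in W$ with
$$\mathbb E\sum_{c,J}w_c\xi_{c,J}y_{c,J}\le\beta\,\mathbb E|y|_w+\delta m.\tag{1}$$

**Step 2: the weights.** Let $p_c=\delta+\sum_{J\in\mathcal J_c}\mathbb Ey_{c,J}$, so that $p_c\in[\delta,3R]$. By continuity there is $\theta>0$ with $\sum_c\min(p_c/\theta,1)=D_0$. Put $w_c=\min(1,\theta/p_c)$.

At most $D_0$ indices have $p_c>\theta$, so $w\in W$. Since $w_cp_c=\min(p_c,\theta)$,
$$\sum_cw_cp_c=\theta D_0,\qquad\sum_c(w_cp_c)^2\le\theta^2D_0.\tag{2}$$

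**Step 3: smoothing.** The variable $y_{c,J}$ has mean at most $p_c$, but it may occasionally be much larger. Smoothing removes these spikes while keeping much of the correlation with $\xi$.

Let $\rho=(s\Lambda)^{-1/2}$, and let $\bar y=T_\rho y$ coordinatewise. By convexity, $\bar y(\xi)\in\mathcal Y$ for every $\xi$. Since $T_\rho$ multiplies degree-one Fourier coefficients by $\rho$,
$$\mathbb E\,\xi_{c,J}y_{c,J}=\sqrt{s\Lambda}\;\mathbb E\,\xi_{c,J}\bar y_{c,J}.\tag{3}$$
We have $0\le y_{c,J}\le2$ and $\Lambda\ge\ln(2/p_c)$. Therefore
$$\mathbb E\,y_{c,J}^{1+1/\Lambda}\le2^{1/\Lambda}p_c\le e\,p_c^{1+1/\Lambda}.$$
Hypercontractivity now gives $\|\bar y_{c,J}\|_{1+s}\le\|y_{c,J}\|_{1+1/\Lambda}\le ep_c$. Hence, for every $a\ge e^2p_c$,
$$\mathbb E(\bar y_{c,J}-a)_+\le a^{-s}\,\mathbb E\,\bar y_{c,J}^{1+s}\le e^{1-s}p_c.\tag{4}$$

**Step 4: one scale at a time.** Partition $[m]$ into the nonempty classes $\{c:2^i\delta\le p_c<2^{i+1}\delta\}$. There are at most $\Lambda$ of them. For a class $B$, let
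$$a_B=e^2\max_{c\in B}p_c,\qquad b_B=\max_{c\in B}w_c.$$
Both $p_c$ and $w_c$ vary by a factor of at most $2$ on $B$. So $a_Bb_B\le4e^2w_cp_c$ for every $c\in B$. Since $\bar y(\xi)\in\mathcal Y$, Lemma 6 gives
$$
\mathbb E\sum_{c\in B,\,J}w_c\xi_{c,J}\min(\bar y_{c,J},a_B)\le e\,a_Bb_BK\sqrt{dR|B|}\le4e^3K\sqrt{dR}\,\Big(\sum_{c\in B}(w_cp_c)^2\Big)^{1/2}.
$$
By Cauchy–Schwarz and (2), the sum over all classes is at most $4e^3K\theta\sqrt{dR\Lambda D_0}$. By (4) and (2), the parts removed by truncation contribute at most $Re^{1-s}\theta D_0$. With (3), we obtain
$$
\mathbb E\sum_{c,J}w_c\xi_{c,J}y_{c,J}\le4e^3K\Lambda\theta\sqrt{sdRD_0}+R\sqrt{s\Lambda}\,e^{1-s}\theta D_0 .
$$
The first term equals $\beta\theta D_0/2$, by the choice of $D_0$. The second is at most $\beta\theta D_0/2$, by $\sqrt s\le e^{s/2}$ and the choice of $s$. Finally,
$$\beta\theta D_0=\beta\sum_cw_cp_c\le\beta\,\mathbb E|y|_w+\delta m.$$
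This proves (1). ∎

**Lemma 8.** In time $n^{O(\ell)}\mathrm{poly}(m/\delta)$, one can compute a random $w\in W$ with $\mathbb E\,\Phi(w)\le3\delta m$.

*Proof.* Let $w^*$ be the vector from Proposition 7. Run $T=\lceil(4R/\delta)^2\rceil$ steps of projected gradient descent on the polytope $W$.

At step $j$, with current point $w^j$, draw fresh signs $\xi$. By (P4), find $y\in\mathcal Y$ within $\delta$ of the maximum in the definition of $\Phi(w^j)$. Use the gradient $g^j_c=\sum_J(\xi_{c,J}-\beta)y_{c,J}$.

We have $\|g^j\|_2\le4R\sqrt m$, and $W$ has diameter at most $\sqrt m$. Take step size $\eta=1/(4R\sqrt T)$. Projection does not increase distances, so
$$\|w^{j+1}-w^*\|^2\le\|w^j-w^*\|^2-2\eta\langle g^j,w^j-w^*\rangle+\eta^2\|g^j\|^2 .$$
Summing gives $\frac1T\sum_j\langle g^j,w^j-w^*\rangle\le4Rm/\sqrt T\le\delta m$.

Conditionally on the past, $\mathbb E\langle g^j,w^j\rangle\ge\Phi(w^j)-\delta$ and $\mathbb E\langle g^j,w^*\rangle\le\Phi(w^*)\le\delta m$. Since $\Phi$ is convex, the average $w=\frac1T\sum_jw^j$ has $\mathbb E\,\Phi(w)\le3\delta m$. ∎

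## 4. The reweighted SDP: proof of Theorem 4

Take
$$\beta=\frac\gamma{4R^2},\qquad\delta=\frac\gamma{48R^2mn^{10}}.$$
Then $D_0=O(D(\gamma))$.

**Algorithm.**

1. Compute $w$ by Lemma 8. Let $A=\{c:w_c\ge1/2\}$.
2. Find $\tilde{\mathbb E}\in\mathcal M$ minimizing $\sum_cw_c\,\tilde{\mathbb E}f'_c(x[c])$, up to additive error $\delta$.
3. For each $c\in A$ and $J\in\mathcal J_c$, output the sign of $\tilde{\mathbb E}\chi_{c,J}$.

Since $w\in W$, we have $m-|A|\le2D_0$. Also, $w$ is independent of the $f_c$.

**Comparison with the planted solution.** Put
$$\hat y_{c,J}=1-\chi_{c,J}(x^*)\,\tilde{\mathbb E}\chi_{c,J}.$$
By (P2), applied to $\tilde{\mathbb E}$ and the evaluation at $x^*$, we have $\hat y\in\mathcal Y$. It suffices to show that $\hat y_{c,J}<1$ for $c\in A$.

Let $a_{c,J}=-\hat f_c(J)\chi_{c,J}(x^*)$, where $\hat f_c(J)$ is the Fourier coefficient. Since $f_c$ takes values in $[0,1]$ and $J\ne\emptyset$, we have $|a_{c,J}|\le1/2$. By (a),
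$$f_c(u)-f_c(x^*[c])=\sum_{J\in\mathcal J_c}a_{c,J}\big(1-\chi_{c,J}(x^*)u_J\big).\tag{5}$$
The evaluation at $x^*$ is feasible in step 2. So (c) and (P1) give
$$\sum_{c,J}w_ca_{c,J}\hat y_{c,J}\le\sum_cw_c\big(\tilde{\mathbb E}f'_c(x[c])-f'_c(x^*[c])\big)\le\delta.\tag{6}$$

For every $u$, the expectation of (5) is at least $\frac\gamma{2R}\sum_J(1-\chi_{c,J}(x^*)u_J)$. Indeed, either both quantities vanish, or the first is at least $\gamma$ by (b) while the second is at most $\gamma$. Applying (P1) and summing over $c$,
$$\sum_{c,J}w_c(\mathbb Ea_{c,J})\hat y_{c,J}\ge\frac\gamma{2R}|\hat y|_w.\tag{7}$$
Subtracting (6) from (7) gives
$$\frac\gamma{4R}|\hat y|_w\le\delta+Z,\tag{8}$$
where
$$
Z=\max_{y\in\mathcal Y}\Big[\sum_{c,J}w_c(\mathbb Ea_{c,J}-a_{c,J})y_{c,J}-R\beta|y|_w\Big]\ge0 .
$$

**Bounding $Z$.** Condition on $w$. We have $Z\le\sum_{J\subseteq[k]}Z_J$, where
$$Z_J=\max_{y\in\mathcal Y}\Big[\sum_{c:\,J\in\mathcal J_c}w_c(\mathbb Ea_{c,J}-a_{c,J})y_{c,J}-\beta|y|_w\Big].$$
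For $v\in[-1,1]^I$, let $\Psi(v)$ be defined like $\Phi(w)$, with each $\xi_i$ replaced by $v_i\xi_i$. The function $\Psi$ is convex and equals $\Phi(w)$ at every vertex of the cube. Hence $\Psi\le\Phi(w)$ on the whole cube.

Fix $J$, and let $a'$ be an independent copy of $a$. By Jensen's inequality, replacing $\mathbb Ea_{c,J}$ with $a'_{c,J}$ does not decrease $\mathbb EZ_J$. The differences $v_{c,J}=a'_{c,J}-a_{c,J}$ lie in $[-1,1]$, are symmetric, and are independent over $c$. Multiplying them by independent signs therefore preserves their joint distribution. Setting the other coordinates of $v$ to zero, we get
$$\mathbb EZ_J\le\mathbb E\,\Psi(v)\le\Phi(w).$$

Averaging over $w$ gives $\mathbb EZ\le3R\delta m$. By Markov's inequality, $Z<\gamma/(16R)$ with probability at least $1-n^{-10}$.

We also have $\delta<\gamma/(16R)$. On this event, (8) gives $|\hat y|_w<1/2$, whatever the adversary does. All terms of $|\hat y|_w$ are nonnegative, so $\hat y_{c,J}<1$ whenever $w_c\ge1/2$. ∎

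The recovered parities form a linear system over $\mathbb F_2$ that $x^*$ satisfies. Gaussian elimination therefore finds an assignment $\hat x$ with
$$\chi_{c,J}(\hat x)=\chi_{c,J}(x^*)\qquad\text{for all }c\in A,\ J\in\mathcal J_c.\tag{9}$$

## 5. Proofs of Theorems 1–3

**Proof of Theorem 2.** Pad each scope to length $k$, and write the noisy equation $c$ as $\chi_{c,J_c}(x)=b_c$. Take $\mathcal J_c=\{J_c\}$ and $f_c(u)=(1-b_cu_{J_c})/2$.

Condition (a) is clear. The gap in (b) is $1-2\eta_c\ge\gamma$. Undoing a flip raises the realized gap from $-1$ to $1$, so (c) holds. Theorem 4 returns the true right-hand sides on $A$. ∎

**Proof of Theorem 3.** Take $f'_c(u)=f_c(u)=1-P_c(\lambda_c\odot u)$ and $\mathcal J_c=\{J\ne\emptyset:\hat P_c(J)\ne0\}$. Conditions (a) and (c) hold, and $f_c(x^*[c])=0$.

For (b), let $z=u\odot x^*[c]$, and suppose $z_J=-1$ for some $J\in\mathcal J_c$. The predicates $v\mapsto P_c(v)$ and $v\mapsto P_c(v\odot z)$ have different Fourier coefficients at $J$, so they are different. They also have equally many satisfying points. Hence some $v$ has $P_c(v)=1$ and $P_c(v\odot z)=0$.

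With probability at least $\gamma$ we have $\lambda_c\odot x^*[c]=v$, and then $f_c(u)=1$. This proves (b).

By (a) and (9), $f_c(\hat x[c])=f_c(x^*[c])=0$ for every $c\in A$. ∎

**Proof of Theorem 1.** We use the Fourier reduction to XOR, as in [FPV15, GHKM23]. For $J\ne\emptyset$, let $q_J=\mathbb E_{u\sim Q}\,u_J$. Call $J$ *large* if $|q_J|\ge\varepsilon/(4R)$.

The algorithm guesses which sets are large. For each large $J$ it also guesses the sign of $q_J$ and a power of two $\gamma_J\in(|q_J|/2,|q_J|]$. There are $O(\log(2/\varepsilon))^R$ guesses. The algorithm tries them all and returns the best assignment found, so it suffices to analyze the correct guess.

For large $J$, the labels $\operatorname{sign}(q_J)(\lambda_c)_J$ are independent over $c$. Each equals $\chi_{c,J}(x^*)$ with probability $(1+|q_J|)/2$. Theorem 2, with parameter $\gamma_J$, recovers $\chi_{c,J}(x^*)$ for all but $m_J$ indices $c$, where
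$$m_J\lesssim D(\gamma_J)\lesssim\varepsilon^2D(\varepsilon)/q_J^2.$$
Since also $m_J\le m$, we get $|q_J|m_J\lesssim\varepsilon\sqrt{mD(\varepsilon)}$. Let $\hat x$ solve all the recovered equations, for all large $J$ together. With high probability this system is satisfied by $x^*$, so $\hat x$ exists.

For a fixed $x$, let $V(x)$ be the expected number of constraints that $x$ violates. Put $g=1-P$. Using $\mathbb E_Qg=0$ and $|\hat g(J)|\le1/2$ for $J\neq\emptyset$,
$$
V(x)=\sum_c\sum_{J\ne\emptyset}\hat g(J)q_J\big(\chi_{c,J}(x\odot x^*)-1\big)\le\sum_{J\ne\emptyset}|q_J|\cdot\#\{c:\chi_{c,J}(x)\ne\chi_{c,J}(x^*)\}.
$$
Hence $V(\hat x)\le\varepsilon m/4+O(\varepsilon\sqrt{mD(\varepsilon)})$.

By Hoeffding's inequality and a union bound over all $2^n$ assignments, with high probability every $x$ violates at most $V(x)+3\sqrt{mn}$ constraints. Since $n\le\varepsilon^2D(\varepsilon)$, the assignment $\hat x$ violates at most $\varepsilon m/4+O(\varepsilon\sqrt{mD(\varepsilon)})$ constraints. This is at most $\varepsilon m$ when $C$ is large enough. ∎

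## 6. Proof of Theorem 5

We use Kikuchi matrices [WAM19] with the degree normalization of [HKM23]. For odd $k$, the decomposition, the Cauchy–Schwarz step and the pruning follow the pattern of [GKM22, HKM23]. Treating a heavy tuple as one new variable in a bipartite matrix follows an idea of Janzer and Manohar [JM24].

Call the left side of Theorem 5 the *width* of the list of monomials. It is subadditive under partitions of the list.

Write each $\chi_c$ as a product of exactly $k$ symbols from $\{1,x_1,\dots,x_n\}$. In this section we write $n$ for the number of symbols, which changes $d$ by a constant factor. Put $h=n/\ell\ge2$, so that $d=\ell h^{k/2}\ln(2h)\ge n$. The width is at most $M$, so we may assume $M\ge n$.

### 6.1 A bound from any split

Let $V$ be a set of $v\ge2\ell$ elements, each labelled by a monomial. Label a subset of $V$ by the product of its elements' labels.

For $i\in V$, define a matrix $E_i$ whose rows are the $\ell$-subsets of $V$ and whose columns are the $(\ell-1)$-subsets. It has a one at $(S,S\setminus\{i\})$ for each $S\ni i$, and zeros elsewhere. Then:

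- Each row and each column contains at most one nonzero entry.
- The ones occupy a fraction $\ell/v$ of the rows and a fraction $(v-\ell+1)/v\ge1/2$ of the columns.
- At each one, the row label times the column label equals the label of $i$.

**Lemma 9.** Let $V_1,\dots,V_{k'}$ be labelled sets, where $k'\le k$, with sizes $2\ell\le v_j\le2\ell h^k$. Suppose the labels in $V_j$ have degree at most $k_j$, where $\sum_jk_j\le k$. Suppose each $\chi_c$ is the product of the labels of elements $i_j(c)\in V_j$. Then for any $J\subseteq[k']$, the width is
$$\lesssim\Big(M\ell\ln(2h)\cdot\max\Big\{\prod_{j\in J}\frac{v_j}\ell,\ \prod_{j\notin J}\frac{v_j}\ell\Big\}\Big)^{1/2}.$$

*Proof.* Let
$$A_c=\bigotimes_{j\in J}E_{i_j(c)}\otimes\bigotimes_{j\notin J}E_{i_j(c)}^\top.\tag{10}$$
These are $N_1\times N_2$ matrices with $\ln(N_1+N_2)\lesssim\ell\ln(2h)$. Each has the same number $\omega=\alpha_1N_1=\alpha_2N_2$ of ones, where
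$$\alpha_1\gtrsim\prod_{j\in J}\ell/v_j,\qquad\alpha_2\gtrsim\prod_{j\notin J}\ell/v_j.$$
If $u$ and $u'$ are the vectors of row and column labels, then $u^\top A_cu'=\omega\chi_c$.

The matrices
$$\Gamma_1=\sum_cA_cA_c^\top+\alpha_1M\,\mathrm{Id},\qquad\Gamma_2=\sum_cA_c^\top A_c+\alpha_2M\,\mathrm{Id}$$
are diagonal, and each has trace $2\omega M$. Put $B_c=\Gamma_1^{-1/2}A_c\Gamma_2^{-1/2}$. By (P3), the width is at most $2M\,\mathbb E\|\sum_c\xi_cB_c\|$.

Since $\Gamma_2\succeq\alpha_2M\,\mathrm{Id}$ and $\sum_cA_cA_c^\top\preceq\Gamma_1$, we have $\|\sum_cB_cB_c^\top\|\le1/(\alpha_2M)$. Likewise $\|\sum_cB_c^\top B_c\|\le1/(\alpha_1M)$. Matrix Khintchine finishes the proof. ∎

For even $k$, take $k$ copies of the symbol set and $|J|=k/2$. This proves Theorem 5 in that case.

### 6.2 Odd arity

Let $k=2r+1$. Number the positions $0,\dots,2r$, and put $J_1=\{1,\dots,r\}$ and $J_2=\{r+1,\dots,2r\}$. For a subset $T$ of $J_1$ or of $J_2$, let $b_T=\ell h^{|T|+1/2}$.

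**Heavy indices.** For nonempty $T$, call $c$ *$T$-heavy* if more than $M/b_T$ indices have the same symbols as $c$ in positions $\{0\}\cup T$. At most $b_T$ such patterns of symbols exist.

Suppose $T\subseteq J_1$; the other case is symmetric. Merge the positions $\{0\}\cup T$ into one position, whose set consists of these patterns padded to size $\lceil b_T\rceil$. Apply Lemma 9 with the merged position and $J_1\setminus T$ on one side, and $J_2$ on the other. The two products are $O(h^{r+1/2})$ and $h^r$.

So any list of $T$-heavy indices has width $O(\sqrt{dM})$. There are $O(1)$ sets $T$. It remains to treat the *light* indices, which are heavy for no $T$.

**Groups.** Let $\tau=\lceil M/n\rceil\le2M/n$. Partition the light indices into at most $2n$ groups, each of size at most $\tau$ and with a common symbol in position $0$. Then:

> $(*)$ For $c$ in a group $G$, and $T$ a subset of $J_1$ or of $J_2$, at most $2M/b_T$ members of $G$ agree with $c$ on $T$.

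For $T=\emptyset$ this follows from the bound on $|G|$. Otherwise it follows from lightness.

Let $\psi_c$ be the product of the symbols of $c$ in positions $1,\dots,2r$. By Cauchy–Schwarz,
$$\Big(\sum_{c\text{ light}}\xi_c\tilde{\mathbb E}\chi_c\Big)^2\le2n\sum_G\tilde{\mathbb E}\Big(\sum_{c\in G}\xi_c\psi_c\Big)^2.$$
The diagonal terms of the last sum total at most $M$. Decouple the other terms, and then restore the diagonal at a cost of at most $4M$. By Jensen's inequality, the width of the light indices is at most
$$
\sqrt{2n(5M+4\,\mathbb EF)},\qquad\text{where } F=\max_{\tilde{\mathbb E}\in\mathcal M}\sum_G\sum_{c,c'\in G}\xi_c\xi'_{c'}\tilde{\mathbb E}\psi_c\psi_{c'}.\tag{11}
$$
Since $n\le d$, it suffices to prove $\mathbb EF\lesssim\tau d$.

**Pruning.** Define $A_c$ by (10), using positions $1,\dots,2r$ and $J=J_1$. It is an $N\times N$ matrix with $\ln N\lesssim\ell\ln(2h)$. It has $\omega_0\gtrsim Nh^{-r}$ ones, where $\omega_0$ does not depend on $c$. Put
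$$\mu=\frac M{\ell h^{k/2}},\qquad\Delta=2^{r+3}\mu.$$

Fix $c\in G$ and pick a uniformly random nonzero entry of $A_c$. Its row includes independent sets $S_j$ for $j\in J_1$, each uniform among the $\ell$-sets containing $i_j(c)$.

For $A_{c'}$ to have a one in this row, we need $i_j(c')\in S_j$ for all $j\in J_1$. At a position where $c'$ differs from $c$, this has probability $(\ell-1)/(n-1)\le1/h$. By $(*)$, the expected sum of this row in $\sum_{c'\in G}A_{c'}$ is at most
$$\sum_{T\subseteq J_1}\frac{2M}{b_T}\,h^{|T|-r}=2^{r+1}\mu=\Delta/4 .$$
The same holds for the column, using $J_2$.

By Markov's inequality, at least half of the ones of $A_c$ have both sums at most $\Delta$. Keep exactly $\omega=\lceil\omega_0/2\rceil$ of these, and call the resulting matrix $\bar A_c$. Then every row sum and column sum of $\sum_{c\in G}\bar A_c$ is at most $\Delta$.

**The matrix.** Let
$$X=\sum_G\sum_{c,c'\in G}\xi_c\xi'_{c'}\,\bar A_c\otimes\bar A_{c'}.$$
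View $X$ as a signed bipartite multigraph with $N^2$ vertices on each side. Each *colour* $(c,c')$ forms a matching of $\omega^2$ edges. There are at most $\omega^2M\tau$ edges in all. Put
$$g=\frac{\omega^2M\tau}{N^2}\gtrsim\frac{M^2}{nh^{2r}}=\ell\mu^2 .$$
Let $\Gamma_1,\Gamma_2$ be the diagonal matrices with entries $\deg(v)+g$ on the two sides. Each has trace at most $2\omega^2M\tau$. Put $B=\Gamma_1^{-1/2}X\Gamma_2^{-1/2}$.

The vertex labels have degree at most $4r\ell\le t$. Along an edge of colour $(c,c')$ they multiply to $\psi_c\psi_{c'}$. So (P3) gives
$$F\le2M\tau\|B\|.\tag{12}$$

**Counting walks.** Let $q=\lceil\ln(2N^2)\rceil\lesssim\ell\ln(2h)$. We bound $\|B\|^{2q}$ by the trace of the $2q$-th power of $\left(\begin{smallmatrix}0&B\\B^\top&0\end{smallmatrix}\right)$. This trace is a signed sum over closed walks of length $2q$, in which a step leaving $v$ has weight $1/(\deg(v)+g)$.

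A walk with colours $(c_j,c'_j)$ has nonzero expected sign only if there are perfect matchings $\pi,\pi'$ of $[2q]$ with $c_j=c_{\pi(j)}$ and $c'_j=c'_{\pi'(j)}$ for all $j$.

Fix $\pi$, $\pi'$ and the starting vertex. The union of $\pi$ and $\pi'$ consists of $\kappa$ alternating cycles, where a doubled edge counts as a cycle. All steps in one cycle use the same group. Sum over the steps in time order.

- At the earliest step of a cycle, the weights of all available edges sum to at most $1$.
- Each of the other $2q-\kappa$ steps has weight at most $1/g$, and its group is already known. Each of $c_j$ and $c'_j$ is either forced by an earlier step or, by the pruning, has at most $\Delta$ possible values. The colour determines the next vertex.

There is one unforced choice for each pair of $\pi$ and each pair of $\pi'$, so $2q$ in all. Exactly $2\kappa$ of them occur at earliest steps. The total weight is therefore at most $g^{\kappa-2q}\Delta^{2q-2\kappa}$.

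For fixed $\pi$,
$$\sum_{\pi'}g^\kappa\Delta^{2(q-\kappa)}=\prod_{i=0}^{q-1}(g+2i\Delta^2).$$
To see this, build $\pi'$ one pair at a time. When $2i+2$ points are unmatched, the least of them has one partner that closes a cycle and $2i$ partners that do not.

There are at most $(2q)^q$ choices of $\pi$, and $2N^2$ starting vertices. Hence
$$\mathbb E\|B\|^{2q}\le2N^2(2q)^qg^{-2q}(g+2q\Delta^2)^q,$$
and so
$$\mathbb E\|B\|\lesssim\sqrt{\frac qg}+\frac{q\Delta}g\lesssim\frac{\ln(2h)}\mu=\frac dM .$$
By (12), $\mathbb EF\lesssim\tau d$. Together with (11), this proves Theorem 5. ∎
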